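# Counting twisted vector bundles on surfaces and rational points on intersections of two quadrics

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

The moduli space of stable rank two bundles on a projective surface becomes simpler as the discriminant $\Delta=4c_2-c_1^2$ grows. The generalized Atiyah–Jones conjecture [AJ] predicts that its homology tends to that of the space of all connections. J. Li [Li] proved this in degrees one and two for every surface; see [CW] for later work. Over a curve, the corresponding topological statement has an arithmetic twin, Siegel's mass formula, which counts bundles over a finite field [HN]. Over surfaces, such counts have been made in special geometries, for example the plane [Yo], by building bundles from sheaves of rank one.

In this paper we prove an asymptotic mass formula on an arbitrary surface, for projective bundles that cannot be built from sheaves of rank one. They are the analogue of $SO(3)$-bundles whose Stiefel–Whitney class is not algebraic. We then deduce Manin's conjecture for a class of Fano varieties of Picard number one, which includes intersections of two quadrics in $\mathbf P^5$.

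Let $k=\mathbf F_q$ with $q$ odd, and let $S$ be a smooth projective geometrically connected surface over $k$. We fix a class $w\in H^2(S,\mu_2)$ **whose image in $\operatorname{Br}(S_{\bar k})$ is not zero**. A *bundle* will mean a $w$-twisted locally free sheaf of rank two [Lb1]. We fix a bundle $G$ and put $\Lambda=\det G$.

Let $\Sigma\subset S$ be an effective divisor, possibly empty, and let $W$ be a bundle on $\Sigma$ with an isomorphism $\det W\cong\Lambda|_\Sigma$. Let $\mathfrak M(\Delta,W)$ be the groupoid of bundles $E$ on $S$ of discriminant $\Delta$, with compatible isomorphisms $\det E\cong\Lambda$ and $E|_\Sigma\cong W$. Its mass is $|\mathfrak M|=\sum 1/\#\operatorname{Aut}$. For a geometrically irreducible variety $Z$ of dimension $e$, we put $\zeta_Z^*=\lim_{s\to e}(1-q^{e-s})\zeta_Z(s)$.

**Theorem 0.1.** *There is an absolute constant $q_0$ such that the following holds for $q\ge q_0$. The groupoid $\mathfrak M(\Delta,W)$ is empty unless $\Delta\equiv\Delta(G)\bmod 4$. As $\Delta\to\infty$ in this class,*
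$$|\mathfrak M(\Delta,W)|\sim \zeta^*_{S-\Sigma}\; q^{\Delta-3\chi(\mathcal O_S(-\Sigma))}.$$

The field is fixed, and $q_0$ does not depend on $S$. The right side is independent of $W$, so restrictions to any curve are equidistributed. Lieblich [Lb1, Lb2] proved asymptotic irreducibility for moduli of twisted sheaves. That controls the count when $\Delta$ is fixed and the field grows, but not in the limit taken here.

The constant is the one predicted by Mumford's principle as formulated in [Li]. If the stable cohomology is freely generated by a copy of $H_i(S)$ in degree $4-i$ for each $i\le3$, then the trace formula suggests the density
$$\prod_{i\le 3}\det\bigl(1-q^{-2}\mathrm{Fr}\mid H^i(S_{\bar k})\bigr)^{(-1)^{i+1}}=\zeta_S^*.$$

Now let $\pi:S\to B$ be a fibration over a curve of genus $g_B$. Assume that its generic fiber $C$ over $K=k(B)$ is smooth and geometrically connected of genus $\gamma\ge2$, and that $\mathbf P(G)$ has odd degree on $C_{\bar K}$. Let $X$ be the moduli space over $K$ of stable twisted bundles on $C$ with determinant $\Lambda$. It is a smooth Fano variety of dimension $3\gamma-3$, with $\operatorname{Pic}X=\mathbf Z\Theta$ and $\omega_X^{-1}\cong\Theta^2$ [Ho].

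Choose an adelic metric on $\Theta$ with values in $q_v^{\mathbf Z}$ at each place $v$. It defines a height $\operatorname{ht}(x)=\deg x^*\Theta\in\mathbf Z$ and measures $\tau_v$ on $X(K_v)$.

**Theorem 0.2.** *Let $q\ge q_0$. Let $U_v\subset X(K_v)$ be nonempty compact open sets, equal to $X(K_v)$ for almost all $v$. Then, as $d\to\infty$,*
$$\#\{x\in X(K):\ \operatorname{ht}(x)=d,\ x\in U_v\ \forall v\}\sim \zeta_B^*\prod_v(1-q_v^{-1})\tau_v(U_v)\cdot q^{2d+(3\gamma-3)(1-g_B)}.$$

This is Manin's conjecture with Peyre's constant and equidistribution [Pe], and no exceptional set is removed. Any such fibration with a section and with $\operatorname{Br}(S_{\bar k})[2]\neq0$ gives examples over a finite extension of $k$, by [dJ]. For $\gamma=2$ we obtain the following.

**Theorem 0.3.** *Let $q\ge q_0$ be odd. Let $Q_1,Q_2$ be quadratic forms on a rank six vector bundle on $B$, with values in the same line bundle, such that $\det(t_1Q_1+t_2Q_2)=0$ is a smooth curve in $B\times\mathbf P^1$. Suppose that $X=\{Q_1=Q_2=0\}\subset\mathbf P^5_K$ is smooth, has a $K$-point, and contains no line over $\bar kK$. Then the conclusion of theorem 0.2 holds for $X$, with $\gamma=2$ and $\Theta=\mathcal O(1)$.*

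For comparison, the circle method over $k(t)$ treats pairs of quadrics in at least nine variables [Vi]. In six variables the main term is smaller than the square root of the number of vectors in the box. For quartic del Pezzo surfaces of higher Picard number and large $q$, see [DLTT, Tn].

We do not treat small $q$, ramified Brauer classes, or classes that vanish over $\bar k$. Nor do we prove the Atiyah–Jones conjecture in its cohomological form.

The proof uses the two tools of [Li] and [OG], namely elementary transformations and the Lefschetz theorem. We count homomorphisms $E\to G(n)$ in two ways. Given $E$, they form a vector space. Given the curve $D$ where the determinant vanishes, they correspond to line subbundles of $G|_D$. Riemann–Roch counts the former when $n$ is large and the latter when $n$ is small. In general these ranges do not overlap, and the next theorem closes the gap.

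For an invertible subsheaf $M$ of a rank two bundle $V$ on a curve, put $s(M)=\deg V-2\deg M$.

**Theorem 0.4.** *There is an absolute constant $c_0$ with the following property. Let $D$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $k$, with class number $J_D$. Let $V$ be a rank two vector bundle on $D$, all of whose line subbundles over $\bar k$ have $s(M)\ge e\geq0$. For $e\le s\le3g$ with $s\equiv\deg V\bmod 2$, the number $Q_s(V)$ of invertible subsheaves with $s(M)=s$ satisfies*
$$\Bigl|Q_s(V)-\frac{J_D\,q^{s+2-2g}}{q-1}\Bigr|\le c_0^g\,q^{7s/12-e/4+1}.$$

On the other side, we need cohomology to vanish almost as early as it can. Let $m$ be the least positive integer with $\chi(E,G(m))\ge0$; it depends only on $\Delta$.

**Theorem 0.5.** *Let $q\ge q_0$. All but $o(q^\Delta)$ of the bundles $E$ of determinant $\Lambda$ and discriminant $\Delta$ satisfy $\operatorname{Ext}^1(E,G(i))=0$ for all $i\ge m+2m^{4/5}$.*

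Section 1 collects elementary facts. Section 2 proves theorem 0.4. Section 3 studies the spaces $\operatorname{Hom}(E,G(n))$, and section 4 proves the remaining theorems.

## 1. Preliminaries

Degrees and lengths are taken over $k$, and $q_x=q^{\deg x}$ for a closed point $x$. We fix a very ample class $H$ containing a smooth curve $C_0$ [Po1], and put $\lambda=H\cdot H$. Outside §2, implied constants may depend on all the fixed data, but never on $\Delta$ or $E$.

For bundles $E,E'$, the sheaves $\det E$ and $\mathcal Hom(E,E')$ are untwisted, and $\Delta(E)=c_2(\mathcal End\,E)$. With $L=c_1(E')-c_1(E)$, Riemann–Roch reads
$$\chi(E,E')=\tfrac12L^2-L\cdot K_S-\tfrac12\bigl(\Delta(E)+\Delta(E')\bigr)+4\chi(\mathcal O_S).\tag{1.1}$$

A projective curve over $k$ or $\bar k$, reduced or not, has trivial Brauer group [CTS, §5.6]. It therefore carries a twisted line bundle, and we may identify twisted sheaves on it with ordinary ones.

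For $V$ of rank two on a smooth curve, let $u(V)=\max(0,-\min_M s(M))$ be its instability. A quotient line bundle $N$ of $\mathcal Hom(V,V')$ gives a nonzero map $V'\to V\otimes N$. Hence
$$2\deg N\ge\deg V'-\deg V-u(V)-u(V').\tag{1.2}$$

**Lemma 1.1.** *Let $V$ have rank two on a smooth connected projective curve having a closed point of degree at most $d$. For $t\ge0$, at most $2q^{t+d}$ line subbundles of $V$ have $s\le t$.*

*Proof.* The wedge of two distinct such subbundles is a nonzero section of a line bundle of degree at most $t$. So they differ on a multiple of the given point whose degree lies in $(t,t+d]$. ∎

Below, $\Gamma\subset S$ denotes an integral curve and $d=H\cdot\Gamma$. We write $\tilde\Gamma$ for its normalization and $\delta$ for the length of $\mathcal O_{\tilde\Gamma}/\mathcal O_\Gamma$. Adjunction and the Hodge index theorem give $-O(d)\le\Gamma^2\le d^2$ and $\delta=O(d^2)$. Since a fixed twist of $\mathcal End\,G$ is globally generated, $u(G|_{\tilde\Gamma})=O(d)$.

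**Lemma 1.2.**

1. *There are at most $q^{d^2/2\lambda+O(d)}$ effective divisors of degree at most $d$, and they satisfy $D^2=O(d^2)$.*
2. *There is a constant $c$ with the following property. Let $\mathcal V$ be a vector bundle on an effective divisor $D$. Suppose that, for every component $\Gamma$, all quotient line bundles of $\mathcal V|_{\tilde\Gamma}$ have degree greater than $c(H\cdot D)(H\cdot\Gamma)$. Then $H^1(D,\mathcal V)=0$.*

*Proof.* (1) The lower bound on $\Gamma^2$ gives $D^2\ge-O(d^2)$. By the Hodge index theorem, only $d^{O(1)}$ line bundles occur. Restricting successively to $C_0$ gives $h^0(D)\le\sum_{0\le i\le d/\lambda}(d-i\lambda+1)$.

(2) The sheaf $\mathcal V$ has a filtration with quotients $\mathcal V(-D')|_\Gamma$, where $D'\geq0$ and $D'+\Gamma\le D$. If such a quotient has $H^1\ne0$, then $\mathcal V$ maps nontrivially to $\mathcal O_\Gamma(K_S+\Gamma+D')$. By Bézout's theorem, this line bundle has degree at most $c(H\cdot D)d$. ∎

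For a line subbundle $A\subset E|_{\tilde\Gamma}$, the *elementary transformation* $E_A$ is the kernel of $E\to E|_{\tilde\Gamma}/A$. It is a bundle with determinant $(\det E)(-\Gamma)$. Moreover $E(-\Gamma)=(E_A)_{A'}$ for a unique line subbundle $A'\subset E_A|_{\tilde\Gamma}$.

**Lemma 1.3.** *We have $\Delta(E_A)=\Delta(E)+2s(A)-\Gamma^2+4\delta'$ with $0\le\delta'\le\delta$.*

*Proof.* The image of $E$ generates the line bundle $E|_{\tilde\Gamma}/A$ over $\mathcal O_{\tilde\Gamma}$, so its colength $\ell$ is at most $\delta$. Hence
$$\chi(E,E)-\chi(E,E_A)=s(A)+2\chi(\mathcal O_\Gamma)+2(\delta-\ell).$$
Now apply (1.1). ∎

Let $\mathcal N(\Delta)$ be the number of bundles of discriminant $\Delta$, of any determinant, up to isomorphism and twisting by $\operatorname{Pic}S$. The hypothesis on $w$ enters through the next lemma.

**Lemma 1.4.**

1. *Over $\bar k$, every nonzero homomorphism of bundles is injective, and $\Delta(E)$ is bounded below.*
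2. *$\mathcal N(\Delta)$ is finite.*
3. *If $D\in|2nH|$ is smooth of genus $g$, then all line subbundles of $G|_D$ over $\bar k$ have $s$ even and $s\ge g-O(n)$.*
4. *If $\det E\cong\Lambda$, then $\Delta(E)\equiv\Delta(G)\bmod4$.*

*Proof.* (1) There is no twisted sheaf of rank one over $\bar k$, which gives the first claim. Consequently $H^0(\mathcal End_0E)=0$, and the quadratic map $\det:H^0(\mathcal End_0E\otimes K_S)\to H^0(2K_S)$ has no nontrivial zero over $\bar k$. Therefore
$$3\chi(\mathcal O_S)-\Delta(E)=\chi(\mathcal End_0E)\le h^0(2K_S).$$

(2) The group $\operatorname{Pic}S/2$ is finite, so we may assume $\det E\cong\Lambda$. By (1) and duality, $\operatorname{Ext}^2(E,G(i))=0$ once $i$ exceeds a constant. By (1.1), all $E$ of a given discriminant embed in a single $G(i)$. They come from the finitely many $k$-points of a Quot scheme.

(3) Apply (1) and lemma 1.3 to the elementary transformation of $G$. We get $2s\ge D^2-O(1)=2g-O(n)$. The parity of $s$ is that of $(w+\Lambda)\cdot D$, which is even.

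(4) For large $n$, a general map $E\to G(n)$ over $\bar k$ degenerates along a smooth $D\in|2nH|$. Apply (3) and lemma 1.3. ∎

## 2. Line subsheaves over curves

In this section we prove theorem 0.4. All constants are absolute. We express $Q_s(V)$ through the number of points of a hyperplane section, whose singularities come from nilpotent Higgs fields on $V$. Sawin [Sa] used this point of view for the sup-norm problem; see also [ST].

We begin with two dimension estimates over $\bar k$. The first is a weak form of a theorem of Cilleruelo and Sols [CS], proved by their method.

**Lemma 2.1.** *If $M\subset V$ is a line subbundle with $s(M)=s'\le3g$, then $h^0(V\otimes M^{-1})\le\frac34(s'-e)+2$.*

*Proof.* We may take $e$ to be the minimal value of $s$. Put $V'=V\otimes M^{-1}$ and $\rho=(s'-e)/2+1$. No nonzero section of $V'$ vanishes on a divisor of degree $\rho$. So $H^0(V')\otimes\mathcal O$ is a subbundle of the rank $2\rho$ tautological bundle $V'^{[\rho]}$ on $\operatorname{Sym}^\rho D$. Hence $c_i(V'^{[\rho]})=0$ for $i>2\rho-h^0(V')$.

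In terms of the usual classes $x$ and $\theta$, we have [ACGH, VIII.2]
$$c(V'^{[\rho]})=(1-x)^{2(\rho+g-1)-s'}\exp\bigl(2\theta/(1-x)\bigr).$$
The map $H^*(\operatorname{Jac}D)[x]\to H^*(\operatorname{Sym}^\rho D)$ is injective in degrees at most $\rho$, by the weak Lefschetz theorem. For $i=\lfloor\rho/2\rfloor\le g$, the class $c_i$ contains the term $(2\theta)^i/i!$ and is therefore nonzero. Thus $h^0(V')\le(3\rho+1)/2$. ∎

For a line subbundle $M$, let $N_M=\det V\otimes M^{-2}$. It has degree $s(M)$.

**Lemma 2.2.** *The pairs consisting of a line subbundle $M\subset V$ with $s(M)\le s$ and a divisor in $|\omega_D\otimes N_M^{-1}|$ form a set of dimension at most $\sigma:=g+s/6-e/2$.*

*Proof.* Consider the stratum where $s(M)=s'$ and $h^1(N_M)=r\ge1$. Here $h^0(N_M)=s'+1-g+r$, and the divisor moves in a $\mathbf P^{r-1}$. The tangent space to the Quot scheme at $M$ is $H^0(N_M)$. So the stratum has dimension at most
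$$s'-g+2r.\tag{2.1}$$
If $h^0(N_M)=0$, this equals $g-2-s'\le\sigma$.

Otherwise, the image of $H^0(N_M)\otimes H^0(\omega_DN_M^{-1})\to H^0(\omega_D)$ has dimension at least $h^0(N_M)+r-1$, by Hopf's lemma. As in Martens' theorem, $N_M$ then lies in a subset of $\operatorname{Pic}D$ of dimension at most $2g-s'-2r$. It determines the class of $M$ up to finitely many choices. By lemma 2.1, the stratum has dimension at most
$$(2g-s'-2r)+\bigl(\tfrac34(s'-e)+1\bigr)+(r-1).\tag{2.2}$$
One third of (2.1) plus two thirds of (2.2) equals $g+s'/6-e/2$. ∎

We next choose an exact sequence $0\to L_1\to V\to L_2\to0$ of vector bundles over $k$ with $8g\le s_1:=s(L_1)\le30g+1$.

To see that one exists, twist $V$ to have degree $30g$ or $30g+1$. It then has at least $q^{28g+2}$ sections. By semistability, each line subbundle contains at most $q^{15g+2}$ of them. So at least $q^{13g}$ subbundles have $s\le30g+1$. By lemma 1.1, applied with a point of a canonical divisor, at most $2q^{10g}$ of these have $s<8g$.

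Put $N=\omega_DL_2L_1^{-1}$. The extension class is a nonzero linear form $\xi$ on $H^0(N)$. Put
$$a=\tfrac12(s_1+s)\ge4g,\qquad b=2g-2+\tfrac12(s_1-s)\ge2g,\qquad a'=a+1-g,\qquad b'=b+1-g,$$
$$T=\{(Z_1,Z_2)\in\operatorname{Sym}^aD\times\operatorname{Sym}^bD:\ Z_1+Z_2\in|N|\}.$$
The variety $T$ is a $\mathbf P^{a'-1}\times\mathbf P^{b'-1}$-bundle over $\operatorname{Pic}^aD$, of dimension $t=a+b-g=O(g)$. The sum map $\varpi:T\to|N|=\mathbf P^t$ is finite. Let $T_\xi$ be the preimage of the hyperplane $\xi=0$, and let $U=T-T_\xi$. Then $U$ is smooth and affine.

Let $M$ be a line bundle of degree $(\deg V-s)/2$. Since $H^0(L_1M^{-1})=0$, the space $H^0(VM^{-1})$ is the left kernel of the pairing
$$H^0(L_2M^{-1})\times H^0(\omega_DL_1^{-1}M)\to H^0(N)\xrightarrow{\ \xi\ }k.$$
So the corresponding fiber of $U$ has $q^{b'-1}(q^{a'}-q^{h^0(VM^{-1})})/(q-1)$ points. We sum over $M$ and use $Q_s(V)=\sum_M(q^{h^0(VM^{-1})}-1)/(q-1)$. The result is
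$$Q_s(V)=J_D\,\frac{q^{a'-b'}-q^{-b'}}{q-1}+q^{-b'}\bigl(q\,\#T_\xi(k)-\#T(k)\bigr),\qquad a'-b'=s+2-2g.\tag{2.3}$$

**Lemma 2.3.** *The singular locus of $T_\xi$ has dimension at most $\sigma$. The preimage $T_i$ of a general linear subspace of codimension $i$ in $|N|$ is smooth.*

*Proof.* Let $Z_0=\gcd(Z_1,Z_2)$. The differential of the sum map is induced by the inclusions of $\mathcal O(Z_1)/\mathcal O$ and $\mathcal O(Z_2)/\mathcal O$ in $\mathcal O(Z_1+Z_2)/\mathcal O$. Hence the image of $d\varpi$ is the tangent space of the linear system $Z_0+|N(-Z_0)|$.

At a singular point of $T_\xi$, the form $\xi$ therefore kills $H^0(N(-Z_0))$. By duality, $L_2(-Z_0)$ lifts to $V$. The saturation of the lift is $M=L_2(-Z')$ with $Z'\le Z_0$. We have $s(M)=2\deg Z'-s_1\le s$, and $Z_1+Z_2-2Z'\in|\omega_DN_M^{-1}|$. The subbundle $M$ and this divisor determine $(Z_1,Z_2)$ up to finitely many choices. So lemma 2.2 gives the first claim.

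The locus where $\deg Z_0=\rho$ has dimension at most $t-\rho$, because one of $\rho$ and $a-\rho$ is at least $2g$. On this locus $d\varpi$ has corank $\rho$. Hence the pairs consisting of a hyperplane and a singular point of its preimage form a set of dimension at most $t-1$. The variety of point–hyperplane flags is homogeneous of dimension $2t-1$, and the flags incident to a given linear subspace have dimension $t-1$. A general subspace therefore avoids all bad flags, which means that $T_i$ is smooth. ∎

Write $\beta(Z)$ for the sum of the geometric $\ell$-adic Betti numbers of $Z$. The next proof combines the method of Katz [Ka3] with the specialization principle of Wan and Zhang [WZ].

**Lemma 2.4.** *We have $\beta(T)+\beta(T_\xi)\le\exp(O(g))$.*

*Proof.* Clearly $\beta(T)=4^ga'b'$. The hyperplane class is $z=x_1+x_2$, and by [ACGH, VII.5]
$$\chi(T_i)=\int_T\Bigl(\frac z{1+z}\Bigr)^i(1+x_1)^{a'}(1+x_2)^{b'}\exp\Bigl(-\frac\theta{1+x_1}-\frac\theta{1+x_2}\Bigr).$$
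By Poincaré's formula, each number $\int_Tx_1^{i_1}x_2^{i_2}\theta^l/l!$ is zero or a trinomial coefficient, so it is at most $3^g$. The absolute values of the relevant coefficients of the integrand add up to $\exp(O(g))$; to see this, evaluate a majorant at $x_1=x_2=1/4$. Weak Lefschetz and duality now give $\beta(T_i)\le|\chi(T_i)|+4\beta(T)\le\exp(O(g))$.

The affine weak Lefschetz theorem [Ka2, 3.4.1] applies to a smooth variety with a quasi-finite map to projective space. It says that restriction to a general hyperplane section is injective on cohomology below the middle degree. Hence $H^i(U)$ injects into $H^i(T'-T_\xi)$, where $T'=T_{t-i}$ has dimension $i$. This group has the same dimension as $H^i_c(T'-T_\xi)$.

Take a general linear form $\xi_1$, and let $f:\mathcal U\to\mathbf A^1$ be the family with fibers $T'-T_{\xi+y\xi_1}$. It is an affine morphism from a smooth variety of dimension $i+1$. By Artin's theorem, $Rf_!\mathbf Q_\ell[i+1]$ lies in perverse degrees $\ge0$ [BBD, 4.1]. So $R^if_!\mathbf Q_\ell$ has no section with finite support, and its stalk at $0$ is no larger than its generic stalk. Therefore $\dim H^i(U)\le\beta(T_{t-i})+\beta(T_{t-i+1})$. Finally, $\beta(T_\xi)\le\beta(T)+\beta(U)$. ∎

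*Proof of theorem 0.4.* We argue as in [Ka1]. Let $\iota:T_\xi\to T$ be the inclusion, and let $\sigma_0=\max(0,\dim\operatorname{Sing}T_\xi)\le\sigma$. The Gysin map
$$\mathbf Q_\ell(-1)[t-1]\to\iota^!\mathbf Q_\ell[t+1]$$
is a map of perverse sheaves on $T_\xi$, and an isomorphism off the singular locus. Its cone therefore has no hypercohomology above degree $\sigma_0$. Also $H^i(U)=0$ for $i>t$. Hence $H^i(T_\xi)(-1)\cong H^{i+2}(T)$ for $i>t+\sigma_0$.

The trace formula, Deligne's bounds and lemma 2.4 give
$$|q\,\#T_\xi(k)-\#T(k)|\le\exp(O(g))\,q^{(t+\sigma+2)/2}.$$
Insert this in (2.3). We have $(t+\sigma+2)/2-b'=7s/12-e/4+1$ and $J_Dq^{-b'}\le4^g$, and the theorem follows. ∎

The Weil bound gives $J_D\ge(\sqrt q-1)^{2g}\geq(q/4)^g$ for $q\geq 4$. If $e\ge0.99g$ and $|s-2g|\le0.01g$, the main term is thus at least $4^{-g}q^{0.99g+1}$, while the error is at most $c_0^gq^{0.925g+1}$. This determines $q_0$.

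**Corollary 2.5.** *There is an absolute constant $q_0$ such that, if $q\ge q_0$, $e\ge0.99g$ and $|s-2g|\le0.01g$, then the error bound in theorem 0.4 is at most $2^{-g}$ times the main term.*

## 3. Homomorphisms to a fixed bundle

From now on $\Delta\equiv\Delta(G)\bmod4$ is large, and $E$ denotes a bundle of determinant $\Lambda$ and discriminant $\Delta$. Put $\mathcal H=\mathcal Hom(E,G)$, and write $\chi(i)$, $h^0(i)$, $h^1(i)$ for the invariants of $\mathcal H(i)$. We have $\chi(i)=2\lambda i^2-\Delta/2+O(i)$ for $i\geq1$, and $H^2(\mathcal H(i))=0$ once $i$ exceeds a constant. With $m$ as in the introduction, put
$$j=\lfloor m^{4/5}\rfloor,\qquad n=m+3j.$$

We call $E$ *regular* if $h^1(m+2j)=0$. In that case $\mathcal H$ is $(n-j+1)$-regular in the sense of Castelnuovo and Mumford. We call $E$ *tame* if
$$u(E|_{\tilde\Gamma})\le u_d:=d(c_1d+\sqrt n)$$
for every integral curve $\Gamma$ of degree $d\le\lambda j$, and *wild* otherwise. The constant $c_1$ is chosen large enough to absorb the terms $O(d^2)$ in lemmas 3.4 and 4.2.

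If $E$ is tame, then (1.2) gives $H^1(C_0,\mathcal H(i))=0$ for $i\ge i_0$, where $i_0=O(\sqrt n)$.

**Proposition 3.1.** *The sum of $q^{h^1(n)}$ over all tame irregular $E$ is $o(q^\Delta)$.*

The proof needs two lemmas.

**Lemma 3.2.** *For $z\ge1$, at most $q^{\Delta-z+O(n^{3/2})}$ tame bundles have $h^1(m)=z$.*

*Proof.* We have $h^0(m)\ge z>0$. Choose a line bundle $N$ of least degree $N\cdot H=\nu\lambda$ for which there is a nonzero map $\varphi:E\to G':=G\otimes N$. Then $0\le\nu\le m$, and $h^0(i)=0$ for $i<\nu$. Restricting successively to $C_0$ gives
$$z\le h^0(m)\le\sum_{\nu\le i\le m}\bigl(4\lambda i+O(\sqrt n)\bigr)=\tfrac12\Delta-2\lambda\nu^2+O(n^{3/2}).$$
Let $D\in|2N|$ be the divisor of $\det\varphi$. By lemma 1.2, there are at most $q^{\Delta/2-z+O(n^{3/2})}$ possible pairs $(N,D)$. We show that each pair comes from at most $q^{\Delta/2+O(n^{3/2})}$ bundles.

By minimality, $\varphi$ vanishes at only finitely many points. So $F=\operatorname{coker}\varphi$ is a pure sheaf on $D$ which is generically invertible. Minimality also gives $\operatorname{Hom}(E,G'(-1))=0$. A bounded number of restrictions to $C_0$ then shows that
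$$\operatorname{ext}^2(G',E)=\hom(E,G'\otimes K_S)=O(n).$$
Hence $\operatorname{ext}^1(G',F)\le\operatorname{ext}^1(G,G)+\operatorname{ext}^2(G',E)=O(n)$. By (1.1),
$$\hom(G',F)=\tfrac12\Delta-\tfrac12D^2+O(n).$$
The bundle $E$ is the kernel of a surjection $G'\to F$, and $-\chi(\mathcal O_D)=D^2/2+O(n)$. So it suffices to prove
$$\sum_F\frac1{\#\operatorname{Aut}F}\le q^{-\chi(\mathcal O_D)+O(n^{3/2})},\tag{3.1}$$
where the sum runs over the sheaves $F$ that occur.

The map $\operatorname{Pic}D\to\prod_\Gamma\operatorname{Pic}\tilde\Gamma$ is surjective. So there is a twisted line bundle $P$ on $D$ such that $G'\otimes P^{-1}$ has degree between $c'nd$ and $(c'n+2)d$ on each $\tilde\Gamma$, where $c'$ is a large constant. By lemma 1.2(2), $H^1(G'\otimes P^{-1}(-n-1))=0$. Thus $G'\otimes P^{-1}(-n)$ is globally generated, and so is its quotient $F'(-n)$, where $F'=F\otimes P^{-1}$.

The sections of $F'$ that fail to generate it at a given generic point form a subspace of codimension greater than $n$. There are $O(n)$ generic points. So at least $\frac12q^{\chi(F')}$ sections generate $F'$ generically.

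Dualizing such a section gives an ideal of $\mathcal O_D$, which determines $F'$ and the section up to isomorphism (compare [PT]). Its colength $l=\chi(F')-\chi(\mathcal O_D)$ does not depend on $F$ and is $O(n^2)$, because $\chi(G',F)=2\chi(F')-\deg_D(G'\otimes P^{-1})$. Hence the left side of (3.1) is at most
$$2q^{-\chi(\mathcal O_D)-l}\,\#\operatorname{Hilb}^l(D)(k).$$

We bound the last factor by counting all subschemes of $S$ supported on $D$. The point count of the punctual Hilbert scheme [ES, Gö] gives, for $0<y<1$,
$$\log\sum_l\#\operatorname{Hilb}^l(D)(k)\,q^{-l}y^l\le\sum_{i,r\ge1}\frac{\#D(\mathbf F_{q^r})}{rq^r}\,y^{ir}=O\Bigl(\frac n{1-y}\Bigr).$$
Here we used $\#D(\mathbf F_{q^r})\le(H\cdot D)(q^r+1)$. Taking $y=1-n^{-1/2}$ proves (3.1). ∎

For tame $E$ and $i>i_0$, put $\kappa_i=h^1(i-1)-h^1(i)$. This is the dimension of the cokernel $K_i$ of $H^0(\mathcal H(i))\to H^0(C_0,\mathcal H(i))$. The following is a case of Macaulay's growth bound.

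**Lemma 3.3.** *If $\kappa_i<i-i_0$, then $\kappa_{i'}\le\kappa_i$ for all $i'\ge i$.*

*Proof.* We work over $\bar k$. A base point free pencil in $H^0(\mathcal O_{C_0}(1))$, coming from $S$, makes $\bigoplus_{l>i_0}K_l$ a $\bar k[x,y]$-module generated in degree $i_0+1$. Let $K'$ be the module with the same generators and only the relations of degree at most $i$.

Since $\dim K'_i=\kappa_i<i-i_0$, no generator spans a free submodule. So $K'$ is torsion. For general $x$, the quotient $K'/xK'$ is then a graded $\bar k[y]$-module of finite length, with relations in degrees at most $i$. It vanishes in degrees $\ge i$. Thus $x:K'_l\to K'_{l+1}$ is surjective for $l\ge i$, and $\kappa_{i'}\le\dim K'_{i'}\le\kappa_i$. ∎

*Proof of proposition 3.1.* Let $E$ be tame and irregular. Let $i_1\ge m+2j$ be the largest integer with $h^1(i_1)\ne0$, and let $\eta$ be a nonzero linear form on $H^1(\mathcal H(i_1))$.

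Let $0\ne f\in H^0(\mathcal O_S(j))$. By (1.2), tameness and lemma 1.2(2), the sheaf $\mathcal H(i_1)$ has no $H^1$ on the divisor of $f$. So $f:H^1(\mathcal H(i_1-j))\to H^1(\mathcal H(i_1))$ is surjective. The linear map $f\mapsto\eta\circ f$ is therefore injective, and
$$h^1(i_1-j)\ge h^0(\mathcal O_S(j))\ge\tfrac12(j+1)(j+2).$$

Since $h^1(i_1+1)=0$, we have $\kappa_i\ge j/2$ for some $i>m+j$. By lemma 3.3, $\kappa_i\ge j/2$ for all $i$ with $m<i\le m+j$. Hence $h^1(n)\le h^1(m)-j^2/2$. By lemma 3.2, the sum in question is at most $q^{\Delta-j^2/2+O(n^{3/2})}$. This is $o(q^\Delta)$, because $j^2\sim n^{8/5}$. ∎

**Lemma 3.4.** *The number of wild bundles is $O(q^{\Delta-\sqrt n})\cdot\max_{\Delta'<\Delta}\mathcal N(\Delta')q^{-\Delta'}$.*

*Proof.* Choose $\Gamma$ and $A\subset E|_{\tilde\Gamma}$ with $s(A)<-u_d$. By lemma 1.3, $t=\Delta-\Delta(E_A)$ satisfies $t\ge2u_d-O(d^2)$, and $s(A')=t/2+O(d^2)$. We recover $E$ from $E_A$, $\Gamma$ and $A'$. By lemmas 1.1 and 1.2, the number of wild $E$ is at most
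$$\sum_{d\ge1}q^{O(d^2)}\sum_{t\ge2u_d-O(d^2)}\mathcal N(\Delta-t)\,q^{t/2}.$$
For $c_1$ large, this gives the claim. ∎

It remains to describe the determinant of a random homomorphism. We fix a large integer $R$. The symbol $\varepsilon$ will denote any quantity that tends to $0$ when first $\Delta\to\infty$ and then $R\to\infty$, uniformly in all other choices. The next lemma adapts Poonen's sieve [Po1, Po2].

Let $Z$ be $S$ or $\Sigma_{\rm red}$, and put $r=\dim Z$. Let $Z_0\subset Z$ be a closed subscheme, independent of $\Delta$, such that $U=Z-Z_0$ is smooth and has no point of degree less than $R$. Let $(\mathcal V,P)$ be either $(\mathcal O_Z(2n),\mathrm{id})$ or $(\mathcal Hom(E,G(n)|_Z),\det)$, where $E$ is a bundle on $Z$ of determinant $\Lambda|_Z$. Assume that $\mathcal V(1-j)$ is generated by a set $\Psi$ of $O(n^2)$ sections.

**Lemma 3.5.** *Let $\varphi$ be uniformly distributed among the sections of $\mathcal V$ with a given restriction to $Z_0$.*

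1. *For large $n$, the $1$-jets of $\varphi$ at the points of $U$ of degree at most $\sqrt n$ are uniformly distributed and pairwise independent.*
2. *With probability $1-\varepsilon$, we have $P(\varphi)\notin\mathfrak m_x^2$ for all $x\in U$.*

*Proof.* The sections of $I_{Z_0}(j-1)$ surject onto every subscheme of $U$ of length at most $j-O_R(1)$ [Po2, lemma 2.1]. Multiplying them by $\Psi$ gives (1). So for $\deg x\le\sqrt n$, the probability that $P(\varphi)\in\mathfrak m_x^2$ is $O(q_x^{-r-1})$. These probabilities add up to $O(q^{-R})$.

For points of higher degree, we work on one of finitely many affine charts of $U$. On the chart, $\mathcal O(1)$ is trivialized, there are étale coordinates $t_1,\dots,t_r$, and a fixed polynomial $e_0\in I_{Z_0}$ is invertible. Let $p=\operatorname{char}k$. Let $g_0,\dots,g_r$ be independent uniformly random polynomials of degree at most $j/p-O_R(1)$, each multiplied by $e_0$.

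We use the following observation. Let $Y$ be quasi-finite over the chart, and let $f_0,\dots,f_r$ be functions on $Y$. Suppose that $Y$ and the $f_i$ are given by data of degree $O(n)$ in boundedly many variables, and that only $f_0$ depends on $g_1,\dots,g_r$. Then with probability $1-n^{O(1)}q^{-\sqrt n}$, the equations $g_i^p=f_i$ have no common solution above a point of degree greater than $\sqrt n$.

Indeed, consider such a point, or an integral subscheme of $Y$ of positive dimension. The restriction of $g_i$ to it is uniform in a space of dimension at least $\sqrt n$ [Po1, lemma 2.5]. So the $i$-th equation holds identically on it with probability at most $q^{-\sqrt n}$. Impose the equations one at a time, ending with $i=0$, and bound the number of components by Bézout's theorem.

Suppose first that $P=\mathrm{id}$ or $\varphi(x)\ne0$. Then some $\psi\in\Psi$ has $dP_\varphi(\psi)(x)\ne0$. Fix $\psi$. Without changing its distribution, we may write
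$$\varphi=\varphi_0+y\psi,\qquad y=g_0^p+\sum_{i\geq1} t_ig_i^p.$$
For fixed $\varphi_0$, regard $F=P(\varphi_0+y\psi)$ as a function of the point and of a variable $y$. The scheme $Y=\{F=0,\ \partial_yF\ne0\}$ is quasi-finite over the chart. At a bad point we have
$$g_i^p=-\partial_{t_i}F/\partial_yF\quad(i\ge1),\qquad g_0^p=y-\sum t_ig_i^p,$$
and the observation applies.

Suppose next that $P=\det$ and $\varphi(x)=0$. Fix $\psi_0,\dots,\psi_3\in\Psi$ forming a basis at $x$, and write $\varphi=\varphi_0+\sum_{i=0}^rg_i^p\psi_i$. Then $-g_i^p$ equals the $i$-th coordinate of $\varphi_0$ at $x$. These coordinates are rational functions of degree $O(n)$, computed from the bilinear form of $\det$. The observation applies again.

There are only $n^{O(1)}$ choices of $\psi$ or of $(\psi_i)$. This proves (2). ∎

Take $R$ larger than the degrees of the singular points of $\Sigma_{\rm red}$. Let $\Phi$ be the set of maps $\phi:W\to G(n)|_\Sigma$ such that the zeros $y$ of $\det\phi$ on $\Sigma_{\rm red}$ are simple, have degree at least $R$, and satisfy $\sum_yq_y^{-1}\le1/R$.

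Conditionally on there being no zero of degree less than $R$, the last sum has mean $O(q^{-R})+o(1)$. So lemma 3.5 gives
$$\#\Phi\ge c_R\,\#\operatorname{Hom}(W,G(n)|_\Sigma),\qquad c_R>0.\tag{3.2}$$

Call $f\in H^0(\mathcal O_S(2n))$ *good* if its divisor $D$ is smooth, has no point of degree less than $R$, and satisfies
$$\sum_{x\in D}q_x^{-2}\le\frac2R,\qquad\Bigl|\log\frac{J_Dq^{1-g}}{q-1}+\sum_{r<R}\frac1r\Bigr|\le R^{-1/2}.\tag{3.3}$$
Here $g$ is the genus of $D$. Put $\Pi_i=\prod(1-q_x^{-i})$, the product being over the points $x\in S-\Sigma$ of degree less than $R$.

**Lemma 3.6.** *Let $\phi\in\Phi$.*

1. *The number of good $f$ extending $\det\phi$ is $(1+\varepsilon)\,\Pi_1\,q^{\chi(\mathcal O_S(2nH-\Sigma))}$.*
2. *For regular $E\in\mathfrak M(\Delta,W)$, the number of $\varphi:E\to G(n)$ extending $\phi$ with $\det\varphi$ good is $(1+\varepsilon)\,\Pi_1\Pi_2\,q^{\chi(\mathcal H(nH-\Sigma))}$.*

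*Proof.* Let $Z_0$ be the union of $\Sigma$ and the points of degree less than $R$. Since $j\to\infty$, regularity shows that $\mathcal H(n)\otimes I_{Z_0}$ and $\mathcal H(nH-\Sigma)$ have no higher cohomology. So the stated expressions, without the factor $1+\varepsilon$, count the extensions for which $D$ has no point of degree less than $R$. We must show that a proportion $1-\varepsilon$ of these is good.

The divisor $D$ is smooth along $\Sigma$ because $\phi\in\Phi$. By lemma 3.5, it is smooth elsewhere with probability $1-\varepsilon$. The sum $\sum_{x\in D-\Sigma}q_x^{-2}$ has mean $O(q^{-R})+o(1)$, which gives the first inequality in (3.3).

For the second, put $r_0=10\log_qn$. The Weil bound gives
$$\log\frac{J_Dq^{1-g}}{q-1}=\sum_{r\ge1}\frac{q^{-r}\#D(\mathbf F_{q^r})-1}r=\sum_{\substack{x\in D\\ \deg x\le r_0}}q_x^{-1}-\sum_{r\le r_0}\frac1r+O\Bigl(\sum_{x\in D}q_x^{-2}\Bigr)+o(1).$$
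The points on $\Sigma$ contribute at most $1/R$ to the sum of the $q_x^{-1}$. The other events $x\in D$ are pairwise independent, with probability $q_x^{-1}+O(q_x^{-2})$. Their contribution therefore has mean $\sum_{R\le r\le r_0}1/r+O(q^{-R/2})$ and variance $O(q^{-R})$. Chebyshev's inequality completes the proof. ∎

## 4. Proof of the main theorems

We assume $q\ge q_0$. Let $f$ be good, with divisor $D$, and put $V=G(n)|_D$. The maps $E\to G(n)$ with determinant $f$ correspond to line subbundles $M\subset V$, with $E=G(n)_M$. By lemma 1.3, $E$ has discriminant $\Delta$ exactly when $s(M)$ equals the even number
$$s_n=\tfrac12\bigl(\Delta-\Delta(G)+4n^2\lambda\bigr)=2g+o(g).$$
By lemma 1.4(3), corollary 2.5 applies to every subsheaf of $V$ of colength $o(g)$ and to every $s=s_n+o(g)$ of the right parity.

**Lemma 4.1.** *Suppose that $f$ extends $\det\phi$, where $\phi\in\Phi$. Let $Y=D\cap\Sigma$, and let $\ell\subset V|_Y$ be the image of $\phi|_Y$. The number of line subbundles $M\subset V$ with $s(M)=s_n$ and $M|_Y=\ell$ is*
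$$(1+\varepsilon)\exp\Bigl(-\sum_{r<R}\frac1r\Bigr)q^{s_n+1-g-\deg Y}.$$

*Proof.* Let $V'\subset V$ be the preimage of $\ell$, and put $s=s_n-\deg Y$. By corollary 2.5 and (3.3), the number $Q=Q_s(V')$ has the stated size. We must discard the subsheaves contained in $V(-x)$ for some closed point $x$.

If $x\in Y$, then $V'\cap V(-x)$ has colength $\deg x$ in $V'$. So at most $2Q/q_x$ subsheaves are discarded, and at most $2Q/R$ for all these $x$ together.

If $x\notin Y$, we discard $Q_{s-2\deg x}(V')$ subsheaves. By theorem 0.4, this is at most $2Q(q_x^{-2}+2^{-g}q_x^{-7/6})$. Now use (3.3) and $\sum_{x\in D}q_x^{-7/6}=O(g)$. ∎

**Lemma 4.2.** *The number of line subbundles $M\subset V$ with $s(M)=s_n$ and $G(n)_M$ wild is $o(q^{s_n-g})$, uniformly in the good section $f$.*

*Proof.* Let $E=G(n)_M$. Choose $\Gamma$ of degree $d\le\lambda j$ and $A\subset E|_{\tilde\Gamma}$ with $s(A)<-u_d$. Let $\tilde Z\subset\tilde\Gamma$ be the pullback of $D$; it has degree $2nd=o(g)$. Let $A_1$ be the saturation of $A$ in $G(n)|_{\tilde\Gamma}$, and let $z$ be the length of $A_1/A$. Comparing degrees gives
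$$2z=2nd+s(A)-s(A_1).$$
Also, $z$ is the length of the ideal of $\mathcal O_{\tilde Z}$ generated by the wedge of $M$ and $A_1$.

Let $V'$ be the kernel of $V\to(G(n)|_{\tilde\Gamma}/A_1)|_{\tilde Z}$. It depends only on $(\Gamma,A_1)$, and its colength lies between $2nd-\delta$ and $2nd$. The subsheaf $M\cap V'$ determines $M$, and has colength at most $z$ in $M$. Its invariant as a subsheaf of $V'$ therefore lies between $s_n-2nd$ and $s_n-u_d-s(A_1)+\delta$.

By corollary 2.5 and (3.3), each pair $(\Gamma,A_1)$ accounts for $O(q^{s_n-g-u_d-s(A_1)+\delta})$ subbundles $M$. We have $-O(d)\le s(A_1)\le2nd$. By lemmas 1.1 and 1.2, the total is at most
$$q^{s_n-g}\sum_{d\geq1}n\,q^{O(d^2)-u_d}=o(q^{s_n-g}).\qquad∎$$

*Proof of theorems 0.1 and 0.5.* The congruence is lemma 1.4(4). Let $\mathcal P$ be the number of isomorphism classes of pairs $(E,\varphi)$, where $E\in\mathfrak M(\Delta,W)$ and $\varphi:E\to G(n)$ has $\varphi|_\Sigma\in\Phi$ and $\det\varphi$ good. Such pairs have no nontrivial automorphisms.

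They correspond bijectively to the triples $(\phi,f,M)$ of lemma 4.1. Indeed, $f$ fixes the identification of $\det G(n)_M$ with $\Lambda$. The sheaves $G(n)_M|_\Sigma$ and $W$ embed in $G(n)|_\Sigma$ with the same image, and this fixes the framing. By lemmas 3.6(1) and 4.1,
$$\mathcal P=(1+\varepsilon)\,\#\Phi\;\Pi_1\exp\Bigl(-\sum_{r<R}\frac1r\Bigr)q^{\chi(\mathcal O_S(2nH-\Sigma))+s_n+1-g-2nH\cdot\Sigma}.$$
By Riemann–Roch, the exponent equals
$$\Delta-3\chi(\mathcal O_S(-\Sigma))+\chi(\mathcal H(nH-\Sigma)).$$
In particular, (3.2) gives $\mathcal P\ge c'_Rq^{\Delta+\chi(n)}$ with $c'_R>0$.

Each bundle has $O(1)$ framings. By proposition 3.1, the tame irregular bundles contribute $o(q^{\Delta+\chi(n)})$ to $\mathcal P$. By lemma 4.2, summed over $f$, the same holds for the wild ones. The regular bundles are counted by lemma 3.6(2). Comparing the two counts, we find
$$|\mathfrak M(\Delta,W)^{\rm reg}|=(1+\varepsilon)\,\Pi_2^{-1}\exp\Bigl(-\sum_{r<R}\frac1r\Bigr)q^{\Delta-3\chi(\mathcal O_S(-\Sigma))}.$$
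The left side does not depend on $R$, and the constant on the right tends to $\zeta^*_{S-\Sigma}$ as $R\to\infty$. So theorem 0.1 holds for the regular bundles.

Apply this with $\Sigma=\emptyset$ to the finitely many classes of determinants in $\operatorname{Pic}S/2$. Together with proposition 3.1 and lemma 3.4, it gives
$$\mathcal N(\Delta)q^{-\Delta}\le O(1)+o(1)\max_{\Delta'<\Delta}\mathcal N(\Delta')q^{-\Delta'}.$$
By lemma 1.4 and induction,
$$\mathcal N(\Delta)=O(q^\Delta).\tag{4.1}$$
Lemma 3.4 now shows that there are $o(q^\Delta)$ wild bundles. With proposition 3.1, there are $o(q^\Delta)$ irregular bundles. Both theorems follow. ∎

We turn to the fibration $\pi:S\to B$. Write $S_v$ for the fiber at $v$, and put $\rho=3\gamma-3$.

There is a universal bundle on $C\times X$. Indeed, the obstruction in $\operatorname{Br}X$ vanishes over $K^{\rm sep}$, because the degree is odd. Since the geometric Picard group is $\mathbf Z$, it comes from $\operatorname{Br}K$. It vanishes at the point $[G|_C]$, so it is zero.

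A *model* at $v$ is a bundle $E$ on $S\times_B\operatorname{Spec}\mathcal O_v$ with an isomorphism of $\det E$ with a fixed line bundle. If its generic fiber is $x\in X(K_v)$, it defines a lattice
$$\det R\Gamma(\mathcal End_0E)^{-1}\subset\det T_xX.\tag{4.2}$$
Let $\Omega$ be a set of models defined by their reductions $W$ modulo $\mathfrak m_v^l$. We put $\operatorname{vol}(\Omega)=\sum_Wq_v^{-l\rho}/\#\operatorname{Aut}W$.

We have $3\chi(\mathcal O_{lS_v})=-l\rho\deg v$. So, for a finite set $\Xi$ of places, theorem 0.1 shows that the bundles of given determinant which lie in $\Omega_v$ for all $v\in\Xi$ have mass asymptotic to
$$\zeta_S^*\,q^{\Delta-3\chi(\mathcal O_S)}\prod_{v\in\Xi}\frac{\operatorname{vol}(\Omega_v)}{\zeta_{S_v}(2)}.\tag{4.3}$$

**Lemma 4.3.** *Let $E$ be a model of $x\in X(K_v)$. On every small compact open neighborhood $U$ of $x$, one can choose a model for each point so that the lattices (4.2) are locally constant. Let $\Omega$ consist of these bundles, with all identifications of their determinants. Then $\Omega$ is defined modulo a power of $\mathfrak m_v$, and $\operatorname{vol}(\Omega)$ is the measure of $U$ defined by these lattices.*

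*Proof.* The stack of bundles with fixed determinant on the fibers is smooth over $\mathcal O_v$, of relative dimension $\rho$. Near $E$ it has the form $[\mathcal Y/GL_N]$ with $\mathcal Y$ smooth. Counting points modulo $\mathfrak m_v^l$ shows that $\operatorname{vol}$ is the canonical measure on $\mathcal Y(\mathcal O_v)$ divided by that of $GL_N(\mathcal O_v)$.

The stable part of the generic fiber of $\mathcal Y$ is a $GL_N/\mu_2$-torsor over $X$. Choose a local analytic section through $E$, with values in $\mathcal Y(\mathcal O_v)$. Its $GL_N(\mathcal O_v)$-orbit is compact and open. Over $\mathcal O_v$ we have
$$\det T_{\mathcal Y}=\det\mathfrak{gl}_N\otimes\det R\Gamma(\mathcal End_0E)^{-1}.$$
The orbit map is two to one, so by Fubini's theorem the orbit contributes half the measure of $U$. Each bundle has exactly two identifications of its determinant up to isomorphism, indexed by $\mathcal O_v^\times/\mathcal O_v^{\times2}$. The lemma follows. ∎

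At almost every $v$, the moduli scheme is smooth and projective over $\mathcal O_v$. Each point of $X(K_v)$ then has a unique extension with stable special fiber, and the stable models have volume $\tau_v(X(K_v))$.

**Lemma 4.4.** *For almost all $v$, the number $\mathcal N_v(\Delta)$ of bundles, up to twist, which have odd degree on the fibers, discriminant $\Delta$ and unstable restriction to $S_v$ is $O(q_v^{-2}q^\Delta)$. The implied constant does not depend on $v$.*

*Proof.* We may assume that $S_v$ is smooth and has a $k(v)$-point. In this proof, degrees on $S_v$ are taken over $k(v)$. Following Langton, let $A\subset E|_{S_v}$ be the destabilizing subbundle, with $s(A)=-u$ and $u$ odd. Then $\Delta(E_A)=\Delta-2u\deg v$ and $s(A')=u$. By lemma 1.1 and (4.1), the cases $u\ge3$ contribute
$$O\Bigl(q^\Delta\sum_{u\ge3}q_v^{1-u}\Bigr)=O(q_v^{-2}q^\Delta).$$

We claim that a rank two bundle $V$ on $S_v$ has at most $4(q_v+1)$ line subbundles with $s=1$, and at most $4$ if $V$ is stable.

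Two distinct such subbundles $M_i,M_{i'}$ meet over a single point $p_{ii'}$. If $M_1\not\cong M_2$, any third subbundle satisfies $\mathcal O(p_{13}-p_{23})\cong M_2M_1^{-1}$. In genus at least two, a nontrivial class is a difference of two points in at most two ways. The point $p_{13}$ determines the class of $M_3$. So at most four classes $M$ occur.

Each of them has $h^0(VM^{-1})\le1+h^0(N_M)\leq2$. If equality holds, the map $M^{\oplus2}\to V$ drops rank somewhere. Then some section has a zero, and $V$ is unstable. This proves the claim.

The number $a_v=\sup_\Delta\mathcal N_v(\Delta)q^{-\Delta}$ is finite by (4.1). We have shown that $a_v\le O(q_v^{-2})+4(q_v+1)q_v^{-2}a_v$, and the lemma follows. ∎

*Proof of theorem 0.2.* Choose a finite set $\Xi$ of places such that, outside $\Xi$, lemma 4.4 holds, $U_v=X(K_v)$, and the metric on $\omega_X^{-1}$ is given by the stable models.

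By additivity, we may shrink the sets $U_v$ for $v\in\Xi$. We may thus assume that lemma 4.3 applies to $U_v$, and that the lattice (4.2) is $\mathfrak m_v^{-e_v}$ times the lattice of the given metric, for a constant $e_v$. Then $\operatorname{vol}(\Omega_v)=q_v^{-e_v}\tau_v(U_v)$. The determinants of the chosen models are the restrictions of one line bundle $\Lambda'$, which differs from $\Lambda$ by a vertical divisor.

Let $x\in X(K)$ lie in every $U_v$. Glue the chosen models at $v\in\Xi$ to the stable models at the other places. We obtain a bundle $E_x$ on $S$, unique up to twisting by $\operatorname{Pic}B$, with determinant $\Lambda'\otimes\pi^*N$ for some $N$. Riemann–Roch on $B$ gives
$$\Delta(E_x)-3\chi(\mathcal O_S)=-\chi(\mathcal End_0E_x)=2\operatorname{ht}(x)+\sum_{v\in\Xi}e_v\deg v+\rho(1-g_B).\tag{4.4}$$

Let $N$ run through representatives of $\operatorname{Pic}B/2$. There are $2\,\#\operatorname{Pic}(B)[2]$ of them. An elementary transformation along a smooth fiber $S_v$ changes $N$ by $v$, and changes $\Delta$ by an odd multiple of $2\deg v$. So, for $\Delta$ of the appropriate parity, exactly half of the $N$ satisfy the congruence in theorem 0.1. On the other hand, each $x$ contributes total mass $\#\operatorname{Pic}(B)[2]$ to the bundles with these determinants.

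Thus the number of $x$ with $\Delta(E_x)=\Delta$ is the average, over the admissible $N$, of the mass of the bundles satisfying all the local conditions.

We impose these conditions at the places of degree at most $R$ by means of (4.3). By lemma 4.4, the remaining conditions remove a mass $O(q^{\Delta-R})$. Letting $R\to\infty$, we see that the number of points is asymptotic to
$$\zeta_S^*\,q^{\Delta-3\chi(\mathcal O_S)}\prod_{v\in\Xi}q_v^{-e_v}\prod_v\frac{\tau_v(U_v)}{\zeta_{S_v}(2)}.$$
The product converges absolutely, by the Weil bounds, and it is positive. Hence the parity of $\Delta$ is the one given by (4.4), and every large height $d$ occurs.

Finally, $\zeta_S(s)=\zeta_B(s-1)\prod_v(1-q_v^{1-s})\zeta_{S_v}(s)$, and this product converges absolutely near $s=2$. So $\zeta_S^*=\zeta_B^*\prod_v(1-q_v^{-1})\zeta_{S_v}(2)$. Substituting this and (4.4) proves the theorem. ∎

*Proof of theorem 0.3.* Since the discriminant curve is smooth, every quadric in the family over $B\times\mathbf P^1$ has rank at least five. The discriminant double cover $S\to B\times\mathbf P^1$ is smooth and geometrically connected, and its generic fiber $C$ over $B$ has genus two. The planes in the quadrics form an étale $\mathbf P^3$-bundle over $S$, with Brauer class $\alpha$.

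For $x\in X$, the planes through $x$ form a linear $\mathbf P^1$-subbundle over $C$ [HT, §4]. We use two known facts about this construction, valid in characteristic different from two.

* If $X$ has a point over a field, and $\alpha$ vanishes on $C$ over that field, then $X$ contains a line over that field [HT, §4].
* Over $\bar K$, these $\mathbf P^1$-bundles are the projectivization of a universal family, which identifies $X$ with the moduli space of stable rank two bundles on $C$ with fixed odd determinant ([Ne, NR, DR]; see also [IP]).

By the first fact, $\alpha$ is nonzero over $\bar k$. A point $x_0\in X(K)$ gives an $\alpha$-twisted rank two bundle on $C$. Its reflexive extension to $S$ is locally free, and it provides $w$ and $G$.

The family of $\mathbf P^1$-bundles over $C\times X$ has Brauer class $\alpha$. So it lifts to a twisted bundle, which we normalize to be $G|_C$ at $x_0$. Its determinant on $C$ is constant, because every map from $X$ to $\operatorname{Pic}C$ is constant. We obtain a $K$-morphism from $X$ to the moduli space of theorem 0.2. It is an isomorphism by the second fact, and theorem 0.2 applies. ∎
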